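\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\1}{\mathbf 1}
\renewcommand{\O}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathsf E}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\MG}{\mathrm{MG}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
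\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Gys}{\mathrm{Gys}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\fsyn}{\mathrm{fsyn}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator*{\colim}{colim}

\title{The recognition principle for motivic spectra\\ without $\A^1$-invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over any field, effective motivic spectra in the sense of Annala--Hoyois--Iwasa are equivalent to $\P^1$-homotopy invariant sheaves of spectra with framed transfers, and similarly for $\MGL$-modules and finite syntomic transfers. The proof combines a cancellation theorem with a determination of the stable categories with these transfers over an arbitrary base. In the framed case the stable category is strictly larger than the category of motivic spectra.
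\end{abstract}

\section{Introduction}
\subsection{Main results}
Let $S$ be a qcqs scheme. The category $\MS(S)$ of motivic spectra \cite{AI,AHI} is obtained from Nisnevich sheaves of spectra on $\Sm_S$ by imposing excision for smooth blowups and inverting $T=\P^1/\infty$. The affine line is not contracted, so that Hodge cohomology, prismatic cohomology and the $K$-theory of singular schemes are representable. A motivic spectrum $E$ has an infinite $\P^1$-loop sheaf $\omega^\infty E=\mathrm{map}(-,E)$. We determine which structure on a sheaf makes it an infinite $\P^1$-loop sheaf.

For $\star\in\{\fr,\fsyn\}$ let $\Cor^\star(S)$ be the category of framed, respectively finite syntomic, correspondences \cite{EHKSY,EHKSY2}. Let $\D^\star(S)$ be the category of Nisnevich sheaves of spectra on it. We write $F^X=F(X\times-)$. A unit $u$ on $X$ defines an automorphism $\lr u$ of $X$ in $\Cor^\fr(S)$, namely the identity span framed by $u\in K_1(X)$. In $\Cor^\fsyn(S)$ we put $\lr u=\id$.

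\begin{definition}\label{def:inv}
We call $F\in\D^\star(S)$ \emph{$\P^1$-homotopy invariant} if there is a map $\epsilon\colon F^{\Gm}\to F$ in $\D^\star(S)$ such that
\begin{enumerate}
\item $\epsilon$ restricts to $0^*$ on $F^{\P^1\setminus\infty}$ and to $1^*$ on $F^{\P^1\setminus0}$, up to homotopy, and
\item $\epsilon\circ\lr t\simeq\epsilon$, where $t$ is the coordinate of $\Gm$.
\end{enumerate}
These sheaves form a full subcategory $\D^\star_\P(S)$.
\end{definition}
By Mayer--Vietoris, a map satisfying (1) exists if and only if $0^*\simeq1^*\colon F^{\P^1}\to F$. Condition (2) is vacuous for $\star=\fsyn$. If $F$ is $\A^1$-invariant one can take $\epsilon=1^*$.

Our main result (Theorem \ref{thm:main}) is that for every field $k$, the functor $\omega^\infty$ induces equivalences
\[ \MS(k)^\eff\simeq\D^\fr_\P(k)\qquad\text{and}\qquad\Mod_\MGL(\MS(k))^\eff\simeq\D^\fsyn_\P(k). \]
Here $\eff$ denotes the localizing subcategory generated by the smooth $k$-schemes.

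Let $\MS^\star(S)$ be defined like $\MS(S)$, starting from $\D^\star(S)$. We also prove (Theorem \ref{thm:recon} and Proposition \ref{prop:exotic}) that over every qcqs scheme
\[ \MS^\fsyn(S)\simeq\Mod_\MGL(\MS(S))\qquad\text{and}\qquad\MS^\fr(S)\simeq\MS(S)\times\MS^{\mathrm{ex}}(S). \]
The factor $\MS(S)$ consists of the objects on which $\lr{t^2}$ acts trivially. The factor $\MS^{\mathrm{ex}}(S)$ is nonzero unless $S=\emptyset$. So the literal analog of the reconstruction theorem $\SH^\fr(S)\simeq\SH(S)$ is false, and condition (2) above cannot be dropped.

\subsection{Proof overview}
In $\A^1$-homotopy theory, the recognition principle is due to Elmanto--Hoyois--Khan--Sosnilo--Yakerson \cite{EHKSY,EHKSY2}, building on \cite{GP,AGP,GNP}. Reconstruction over a general base is due to Hoyois \cite{Hoy}. Bachmann \cite{Bac} turned these results into a formalism for other kinds of transfers and applied it to finite flat ones. All of this rests on strict $\A^1$-invariance, which is not available here.

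Without $\A^1$-invariance, Gysin maps were constructed by Tang \cite{Tan}. The closest earlier result is that of Zhang \cite[Theorem C]{Zha}. He identifies $\MS(S)$ with twisted sheaves that have transfers along framed finite quasi-smooth morphisms of \emph{all} codimensions and satisfy the $\P^1$-bundle formula. He also constructs finite syntomic transfers on cobordism modules \cite[Proposition 21.3]{Zha}. In his description all deloopings and Gysin maps are part of the data; our task is to recover them from a single sheaf with transfers of codimension zero. The framed case of Theorem \ref{thm:graded} is a form of Zhang's theorem. We include a proof, since it follows quickly from lemmas that we need anyway.

Two devices replace $\A^1$-homotopies. The first is an idempotent $\zeta$ in the group algebra of $\Gm$, closely related to the Bass fundamental theorem of \cite{AHI,Hoy2}. It annihilates objects with a contracting $\Gm$-action and acts as the identity on $T$. The second is that $0\colon\1\to\A^1/\Gm$ is null, which is the mechanism behind infinite excision in \cite{AHI}. It lets us impose an open condition whenever we have a deformation that satisfies the condition for all nonzero parameters $s$. Our deformations add terms $st^n$, and we filter by how large $n$ must be. This kind of filtration comes from Voevodsky's cancellation theorem \cite{Voe} and its finite flat version \cite{Bac}.

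For reconstruction we compare finite syntomic correspondences with germs of deformations of finite quasi-smooth ones, using a form of Segal's scanning map \cite{Seg}. This replaces the cone theorem of \cite{GNP}. For cancellation, the main difficulty is to commute $\Omega_T$ with Nisnevich sheafification. We do this with a moving lemma in the spirit of Chow and Suslin \cite{Sus}, and it is the only place where the base has to be a field.

\subsection{Organization}
In \S\ref{sec:formalism} we set up the categories and construct $\zeta$. In \S\ref{sec:fqs} we study finite quasi-smooth correspondences. We prove reconstruction in \S\ref{sec:recon} and cancellation in \S\ref{sec:cancel}, and deduce the recognition principle in \S\ref{sec:app}.

\subsection{Notation}
Categories are $\infty$-categories, and smooth schemes are finitely presented. In a stable category, a pointed presheaf stands for its suspension spectrum and a scheme $X$ stands for $X_+$. We put
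\[ \A_0=\P^1\setminus\infty,\qquad\A_\infty=\P^1\setminus0,\qquad\Theta=\P^1/\A_\infty\simeq\A^1/\Gm, \]
so that there is a cofiber sequence $\A_\infty/\infty\to T\to\Theta$. Both $\A_0$ and $\A_\infty$ are monoids containing $\Gm$. We abbreviate tensor powers to $T^m$ and $\Theta^m$. A \emph{point} is the henselization of a smooth $S$-scheme at one of its points; presheaves are evaluated on such schemes by taking colimits. Zero loci are derived.

\section{The motivic formalism}\label{sec:formalism}
\subsection{Generalities}
\subsubsection{}
We use the following facts about $\MS(S)$.
\begin{itemize}
\item[(M1)] The sections $0,1,\infty\colon\1\to\P^1$ are homotopic \cite[Theorem 4.1]{AHI}. In particular $0\colon\1\to\Theta$ is null.
\item[(M2)] The Thom space $\Th(\mathcal E)=\P(\mathcal E\oplus\O)/\P(\mathcal E)$ is symmetric monoidal in $\mathcal E$, and so extends to $K$-theory \cite[\S3]{AHI}. The monoidal structure is built from blowups at infinity, so it is compatible with the collapse maps $\Th(\mathcal E)\to\mathbb V(\mathcal E)/(\mathbb V(\mathcal E)\setminus0)$. The $\mathbb E_\infty$-ring $\MGL$ is the Thom spectrum of rank zero $K$-theory, and $\MGL\simeq\colim_mT^{-m}\otimes\Th_{B\GL_m}$ \cite[\S7]{AHI}.
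\item[(M3)] For Nisnevich sheaves of spectra, excision for all smooth blowups follows from excision for the blowups of $X\times\A^n$ in $X\times0$ \cite[Proposition 2.2]{AHI}.
\end{itemize}

\subsubsection{}
Fix $\star$, which we mostly omit from the notation. For $X,Y\in\Sm_S$ let $Q_m(Y)(X)$ be the space of spans $X\leftarrow Z\to Y$ in which $Z$ is a derived scheme, finite and quasi-smooth of virtual codimension $m$ over $X$. If $\star=\fr$, the data include a path $L_{Z/X}+\O^m\simeq0$ in $K(Z)$. This space is pointed by $Z=\emptyset$.

By \cite[Appendix B]{EHKSY2} there is a symmetric monoidal category $\Gys$ with objects $X(n)$, for $n\in\Z$, and mapping spaces $\mathrm{Map}(X(n),Y(n+m))=Q_m(Y)(X)$. The object $\1(1)$ is invertible. A quasi-finite quasi-smooth morphism of virtual dimension zero is flat \cite[Lemma 2.2.1]{EHKSY2}, so the objects $X(0)$ span $\Cor$.

The graph $\{a=t\}\subset\P^1_a\times\A^1_t$, framed by its equation, defines $\delta\colon\P^1\times\A^1\to\1(1)$. We normalize the sign in the definition of $\lr-$ so that
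\begin{equation}\label{eq:delta}\delta(ua,ut)\simeq\lr u\,\delta(a,t).\end{equation}
The restriction of $\delta$ to $t=0$ is empty over $\A_\infty$. It thus defines a map $\Theta\to\1(1)$, and we let $\kappa\colon T\to\1(1)$ be the composite with $T\to\Theta$.

\subsubsection{}
Let $\MG$ be the localization of presheaves of spectra on $\Gys$ that imposes Nisnevich descent and blowup excision in each twist and inverts all $\kappa\otimes X(n)$. There are symmetric monoidal left adjoints
\[ \MS\xrightarrow{\gamma^*}\MS^\star\xrightarrow{r}\MG,\qquad g^*:=r\gamma^*. \]
All three categories are compactly generated by the objects $T^n\otimes X$, $n\in\Z$. Hence the right adjoints $\gamma_*$ and $g_*$ are conservative and preserve colimits.

As functors of $S$, these categories take cofiltered limits with affine transition maps to colimits of presentable categories, because their generators and relations are of finite presentation. By noetherian approximation, it suffices to prove the equivalences of \S\ref{sec:recon} for $S$ noetherian of finite dimension. We assume this from now on. Equivalences of Nisnevich sheaves can then be checked on points.

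\subsubsection{}
The following standard lemma does not require $T$ to be symmetric.

\begin{lemma}\label{lem:tel}
Let $\mathcal A$ be a stable presentably symmetric monoidal category and $T\in\mathcal A$. Let $\mathcal B$ be a symmetric monoidal localization of $\mathcal A[T^{-1}]$, with adjunction $\sigma\colon\mathcal A\rightleftarrows\mathcal B\colon\omega$. Then $E\simeq\colim_nT^{-n}\otimes\sigma\omega(T^n\otimes E)$ for all $E\in\mathcal B$.
\end{lemma}
\begin{proof}
It suffices to show that $\colim(\mathcal A\xrightarrow T\mathcal A\xrightarrow T\cdots)\to\mathcal A[T^{-1}]$ is a localization. This property is stable under base change in $\mathcal A$, so we may let $\mathcal A$ be free on $T$. The functor is then left Kan extension of local systems of spectra along $\Z\times B\Sigma_\infty\to\Omega^\infty\mathbb S$. This map is acyclic by the Barratt--Priddy--Quillen theorem, so restriction along it is fully faithful.
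\end{proof}

\subsection{Weights}
Write $\pi_0X=[\1,X]$, computed in $\MS$. Then $\pi_0\Gm$ is a commutative ring, and it acts on every object with a $\Gm$-action. Denote by $n_*$ the endomorphism of this ring induced by $u\mapsto u^n$.

\begin{lemma}\label{lem:zeta}
The map $\Gm\otimes T\to T$, $(u,a)\mapsto u^2a$, is homotopic to the projection. There is a unique idempotent $\zeta\in\pi_0\Gm$ that maps to $[0]\in\pi_0\A_0$ and $[\infty]\in\pi_0\A_\infty$ and acts as the identity on $T$. It satisfies $n_*\zeta=\zeta$ for all $n\neq0$.
\end{lemma}
\begin{proof}
By (M1) and Mayer--Vietoris, $([0],[\infty])$ lifts to some $\zeta_0\in\pi_0\Gm$.

For $X\in\Sm_S$, the action of $\mathrm{PGL}_2$ on the invertible object $T\simeq\fib(\P^1\to\1)$ gives a homomorphism $\chi\colon\mathrm{PGL}_2(X)\to[X,\1]^\times$ to an abelian group. Let $\tau(b)\in[\A^1,\1]$ be its value on translation by $b$. By conjugation invariance, $\tau(ub)=\tau(b)$ on $\Gm\times\A^1$. Precomposing with $\zeta_0$ in the variable $u$ gives $\tau(0)=\tau(b)$. Hence $\chi$ kills elementary matrices, and so also $\mathrm{diag}(u,u^{-1})$. This proves the first claim.

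Let $I$ be the kernel of $\pi_0\Gm\to\pi_0\A_0\times\pi_0\A_\infty$. It is a quotient of the $\pi_0\Gm$-module $[\1[1],\P^1]$. So an element acting as the identity on $T$ and on $\1$ acts as the identity on $I$. This applies to $\zeta_1=2_*\zeta_0$. Therefore $\nu=\zeta_1^2-\zeta_1\in I$ satisfies $\zeta_1\nu=\nu$ and $\nu^2=0$, and $\zeta=\zeta_1-\nu$ is an idempotent with the required properties.

If $\zeta'$ is another one, then $\zeta(\zeta'-\zeta)=\zeta'-\zeta$. So $\zeta\zeta'=\zeta'$, and by symmetry $\zeta=\zeta'$. Uniqueness gives $n_*\zeta=\zeta$ for even $n\neq0$, and then $n_*\zeta=n_*2_*\zeta=\zeta$ in general.
\end{proof}

If $\Gm$ acts on $E\in\MS$, we write $\zeta E=E[\zeta^{-1}]$ for the summand cut out by $\zeta$. The functor $E\mapsto\zeta E$ preserves colimits.

\begin{lemma}\label{lem:weights}
Let $N$ be an affine space on which $\Gm$ acts linearly with strictly negative weights, and let $\Gm$ act on $T$ and $\Theta$ by scaling. Then $T^m=\zeta T^m\to\zeta(\Theta^m\otimes N)$ is an equivalence.
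\end{lemma}
\begin{proof}
The cofiber of $T^m\to\Theta^m\otimes N$ is an iterated extension of shifts of objects $T^j\otimes E$. Here $E$ is $N/0$ or $(\A_\infty/\infty)^{i}\otimes N$ with $i>0$. The action on $E$ extends to $\A_\infty$, with $\infty$ acting by zero, so $\zeta E=0$. Since $\zeta=2_*\zeta$ and squares act trivially on $T$, we get $\zeta(T^j\otimes E)=0$, and also $\zeta T^m=T^m$.
\end{proof}

Let $z\in\pi_0\mathrm{End}(\1_{\MS^\star})$ be the image of $\zeta$ under $\lr-\colon\Gm\to\1$. This is an idempotent, so $\MS^\star[z^{-1}]$ is a direct factor of $\MS^\star$. If $\star=\fsyn$ then $z=1$. If $\star=\fr$ we denote the complementary factor by $\MS^{\mathrm{ex}}$.

By \eqref{eq:delta}, $\kappa$ identifies scaling by $u$ on $T$ with $\lr u$. Thus $\lr{t^2}=1$ in $\MG$, and consequently $r(z)=1$.

\section{Finite quasi-smooth correspondences}\label{sec:fqs}
\subsection{Germs}
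For a presheaf $P$ put $J_mP(X)=\colim_NP(N)$, where $N$ runs through the étale neighborhoods of the zero section of $\A^m_X$. If $X$ is a point then $J_mP(X)=P(\DD^m_X)$, where $\DD^m_X$ is the henselization of $\A^m_X$ at the origin of the closed fiber. The monoid $\A_0$ acts on $J_mP$ by pullback along $t\mapsto ut$, and $0$ acts as the composite $J_mP\to P\to J_mP$.

Henselization commutes with finite base change and does not alter cotangent complexes. The pro-scheme $\{N\}$ is therefore functorial for correspondences in $X$. Hence $J_m$ preserves presheaves with transfers, and the canonical maps $J_m(P^X)\to(J_mP)^X$ are natural in $X\in\Cor$.

Put $W_m(Y)=J_mQ_m(Y)$. Let $H_m(Y)\subset W_m(Y)$ consist of the germs $Z\to N$ such that $Z\to X$ is quasi-finite along $t=0$. We have maps
\[ H_m(Y)\subset W_m(Y)\xrightarrow{t=0}Q_m(Y), \]
natural in $Y\in\Cor$. For $M\in\{H,W,Q\}$, the product with $\delta$ (respectively $\kappa$) gives compatible maps $T\wedge M_m(Y)\to M_{m+1}(Y)$. We write
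\[ |M(Y)|=\colim_mT^{-m}\otimes M_m(Y)\in\MS. \]

\begin{lemma}\label{lem:H}
The correspondence $\delta^{\otimes m}$ identifies $H_m(Y)$, Nisnevich locally, with the quotient of commutative monoids $Q_0(Y\times\A^m)/\!/Q_0(Y\times(\A^m\setminus0))$. In particular $H_m(Y)^\gp\simeq\Theta^m\otimes Y$ in $\D$. The action of $u\in\Gm$ corresponds to $\lr{u^m}$ times scaling by $u^{-1}$.
\end{lemma}
\begin{proof}
Let $X$ be a point. A finite $X$-scheme is a sum of henselian local schemes. So the quotient is the space of correspondences $X\leftarrow Z\to Y\times\A^m$ sending all closed points of $Z$ to $0$. The map $Z\to\A^m_X$ then factors uniquely through a finite quasi-smooth map $Z\to\DD^m_X$ of codimension $m$.

Conversely, let $Z\to\DD^m_X$ be finite and quasi-smooth of codimension $m$, with $Z$ quasi-finite over $X$ at its closed points. Since $X$ is henselian, $Z$ is finite and quasi-smooth of virtual dimension zero over $X$, hence finite syntomic. Framings correspond to each other because $L_{Z/X}\simeq L_{Z/\DD^m_X}+\O^m$ in $K(Z)$. The last claim follows from \eqref{eq:delta}.
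\end{proof}

\subsection{Scanning}
For $M\in\{H,W,Q\}$ let $M^c_m(Y)\subset M_m(Y)$ be the subpresheaf where the finite map $Z\to N$ is a closed immersion. Here $N=X$ if $M=Q$.

\begin{lemma}\label{lem:scan}
The map $|M^c(Y)|\to|M(Y)|$ is an equivalence.
\end{lemma}
\begin{proof}
Put $\bar M_m=M_m(Y)/M^c_m(Y)$ and fix $m$. Let $V_n=M_m(Y\times\A^n)$. Its sections are sections of $M_m(Y)$ together with a map $x\colon Z\to\A^n$. Let $E_n\subset V_n$ be the locus where $Z\to N\times\A^n$ is a closed immersion.

Imposing the equations $a=x$ (if $M=Q$) or $a=x+t'$ (otherwise, with $t'$ the $n$ new germ coordinates) defines a map $T^n\wedge V_n\to M_{m+n}(Y)$. It takes $T^n\wedge E_n$ into $M^c_{m+n}(Y)$, and for $x=0$ it is the transition map. So the transition map of $\bar M$ factors as
\[ T^n\wedge\bar M_m\to T^n\wedge V_n/E_n\to\bar M_{m+n}. \]
By compact generation it suffices to show that $\colim_nV_n/E_n=0$ in $\MS$.

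Colimits of presheaves are universal, so we may check this after pullback along a section $X\to M_m(Y)$. Working locally on $X$, we may assume that $N$ is affine, and choose a closed immersion $y\colon Z\to\A^j_N$. Now $(x,s)\mapsto(x,sy)$ defines a map $V_n\times\A^1\to V_{n+j}$ that takes $E_n\times\A^1$ and $V_n\times\Gm$ into $E_{n+j}$. Hence $V_n/E_n\to V_{n+j}/E_{n+j}$ factors through $0\colon V_n/E_n\to V_n/E_n\otimes\Theta$, which is null by (M1).
\end{proof}

\subsection{Closed immersions}
A \emph{presheaf with supports} is a presheaf $P$ with a map to the presheaf of closed subsets. We write $P(X,B)$ for the fiber over $B\subset X$. A map of such presheaves is an \emph{equivalence along supports} if it induces equivalences on $P(X,B)$ for all points $X$ and all $B\neq\emptyset$. Let $\bar P$ be the quotient of $P$ by the sections with empty support. The functor $P\mapsto\bar P\in\MS$ preserves colimits and inverts equivalences along supports. A scheme $\A^m\times V$ is always given the support $0\times V$.

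For a presheaf $F$ on derived $S$-schemes, let $\TT_m(F)(X)$ be the space of quasi-smooth closed immersions $Z\to X$, together with an isomorphism of the conormal bundle with $\O^m$ and an element of $F(Z)$. The support is $Z$. The group $\Gm$ acts through the scalar automorphisms of $\O^m$. Along supports, $\TT_m$ preserves colimits and inverts Zariski local equivalences, since $Z$ is then local.

\begin{lemma}\label{lem:cells}
Let $V$ be étale over $\A^d$, and let $P_\bullet$ be the \v Cech nerve of the map
\[ P_0=\A^m\times V\to\TT_m(V),\qquad(f,y)\mapsto(Z(f),y). \]
Then $|P_\bullet|\to\TT_m(V)$ is an equivalence along supports. Moreover each $P_n$ is equivalent along supports, $\Gm$-equivariantly and over $P_0$, to the realization of a simplicial scheme with terms $P_0\times N_i$. Here the $N_i$ are affine spaces with strictly negative weights.
\end{lemma}
\begin{proof}
Let $X$ be a point and consider a section of $\TT_m(V)$ with $Z\neq\emptyset$. Let $\mathcal I$ be the fiber of $\O_X\to\O_Z$. Lifting the basis of the conormal bundle to $\pi_0\mathcal I$ gives functions $f$ and a map $Z\to Z(f)$ that is an isomorphism on conormal bundles. This map is an étale closed immersion of nonempty local schemes, so it is an equivalence. The map $Z\to V$ extends to $X$, because $X$ is henselian and $V$ is étale over $\A^d$. This proves the first claim.

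Let $I\subset\Z[t_1,\dots,t_m]$ be the ideal of the origin. Fix $(f,y)\in P_0(X)$, so that $\mathcal I=f^*I$ (derived pullback). To give functions $f'$ and an $X$-morphism $Z(f)\to Z(f')$ is to give a section of $(f^*I)^{\oplus m}$. The induced map of conormal bundles is the image of this section in $f^*(I/I^2)^{\oplus m}$. Compatibility with the trivializations therefore amounts to a lift of $f'-f$ to $(f^*I^2)^{\oplus m}$. Similarly, a map $y'\colon X\to\A^d$ with an identification $y'|_Z\simeq y|_Z$ amounts to a section $y'-y$ of $(f^*I)^{\oplus d}$.

We obtain a map from $P_1$ to the presheaf of triples $(f,y,s)$, where $s$ is a section of $f^*\mathcal F$ and $\mathcal F=(I^2)^{\oplus m}\oplus I^{\oplus d}$. It is an equivalence along supports. Indeed, $Z(f)\to Z(f')$ is then invertible as before, and $y'$ has a unique lift to $V$ agreeing with $y$ on $Z$. The same holds for $P_n$ and $\mathcal F^{\oplus n}$.

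Now choose a graded free resolution of $\mathcal F^{\oplus n}$ and apply the Dold--Kan correspondence. The generators resolving $I^2$ can be taken in degrees $j\ge2$, and their coefficients have weight $1-j$. Those resolving $I$ can be taken in degrees $j\geq1$, and their coefficients have weight $-j$.
\end{proof}

Put $G=\Omega K$ if $\star=\fr$, and $G=*$ if $\star=\fsyn$. Trivializing the conormal bundle gives a Zariski local epimorphism $\TT_m(G\times Y)\to Q^c_m(Y)$; the factor $G$ records the difference between the framing and the trivialization. Taking its \v Cech nerve, we obtain
\begin{equation}\label{eq:cech}Q^c_m(Y)\simeq|\TT_m(\GL_m^\bullet\times G\times Y)|.\end{equation}
Let $u\in\Gm$ act on $Q^c_m(Y)$ through the scalar automorphism of $\O^m$, that is, by $\lr{u^m}$. Then \eqref{eq:cech} is equivariant. The induced actions on $\GL_m$ and $G$ are by conjugation. They are trivial, because scalars are central and $K$ is a group.

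On derived affine schemes, $G$ is a colimit of smooth affine schemes. Indeed, connective $K$-theory is left Kan extended from smooth $\Z$-algebras \cite[Appendix A]{EHKSY2}. So is $K_0$, by the criterion given there, as it is finitary and invariant under henselian surjections. The colimits involved are sifted, so the same follows for $\Omega K$.

\begin{proposition}\label{prop:Q}
Let $A=\1$ if $\star=\fr$ and $A=\MGL$ if $\star=\fsyn$. Then $A\simeq|Q(S)|$, and the assembly map $|Q(S)|\otimes Y\to|Q(Y)|$ is an equivalence for all $Y\in\Sm_S$.
\end{proposition}
\begin{proof}
Let $\mathcal B_m=G/\GL_m$ be the stack of rank $m$ bundles, equipped with a trivialization in $K$-theory if $\star=\fr$. Let $\Th_m$ be its Thom space. By (M2) the $\Th_m$ form a prespectrum, and zero sections give a map of prespectra $\Th_m\otimes Y\to Q^c_m(Y)$.

We have $\colim_mT^{-m}\otimes\Th_m\simeq A$. For $\star=\fsyn$ this is (M2). For $\star=\fr$ the colimit is the suspension spectrum of $(\colim_m\mathcal B_m)_+$, and $\colim_m\mathcal B_m$ is locally the fiber of $B\GL\to B\GL^+$, which is acyclic.

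We claim that $\Th_m\otimes Y\simeq\zeta Q^c_m(Y)$. The left side has a presentation like \eqref{eq:cech}. So it suffices to show that $T^m\otimes F\to\zeta\overline{\TT_m(F)}$ is an equivalence for $F=\GL_m^n\times G\times Y$. By the remarks above we may instead take for $F$ a scheme $V$ étale over $\A^d$. Lemmas \ref{lem:weights} and \ref{lem:cells} show that the simplicial object $\zeta\bar P_\bullet$ is constant with value $T^m\otimes V$. This proves the claim.

The cofiber of $\Th_m\otimes Y\to Q^c_m(Y)$ is therefore $(1-\zeta)Q^c_m(Y)$. The transition map $\beta\colon T\otimes Q^c_m(Y)\to Q^c_{m+1}(Y)$ satisfies $\beta(a,u\cdot x)\simeq\beta(u^ma,x)$, since both sides change the framing by $u^m\in K_1(\Gm)$. As $m_*\zeta$ acts as the identity on $T$, the map $\beta$ kills $T\otimes(1-\zeta)Q^c_m(Y)$. So the cofibers have colimit zero, and we conclude by Lemma \ref{lem:scan}.
\end{proof}

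\subsection{Quasi-finiteness}
The degree of a rational function on an integral curve is the degree of its divisor of poles on the smooth projective model. Constants have degree zero.

\begin{lemma}\label{lem:degree}
Let $X$ be noetherian, $t\colon N\to\A^m_X$ quasi-finite of finite type, and $\varphi\in\O(N)$. There is a constant $c$ such that for every integral curve $C$ in a geometric fiber of $N\to X$ we have
\[ \deg(\varphi|_C)\le c\cdot\max_i\deg(t_i|_C). \]
The maximum on the right is positive.
\end{lemma}
\begin{proof}
The last claim holds because $t$ is quasi-finite. By noetherian induction, $N$ is a finite union of integral locally closed subschemes on each of which there is a relation $\sum_{j\le e}b_j(t)\varphi^j=0$ with $b_e(t)$ invertible. Here the $b_j$ are polynomials over an open subscheme of $X$. Let $c_0$ bound all of their degrees, and put $h=\sum_i\deg(t_i|_C)$. Use the relation that holds at the generic point of $C$. At each place of $C$ we have $|b_e\varphi|\le\max_j|b_j|$. Hence $b_e\varphi$ and $b_e$ both have degree at most $c_0h$, and $\deg\varphi\le2c_0h$.
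\end{proof}

\begin{proposition}\label{prop:cone}
The map $|H(Y)|\to|W(Y)|$ is an equivalence.
\end{proposition}
\begin{proof}
For a presheaf with supports $P$, let $\Psi(P)$ be the quotient of $J_mP$ by the germs whose support is quasi-finite over $X$ along $t=0$. By Lemma \ref{lem:scan} it suffices to show that $\Psi(Q^c_m(Y))=0$ in $\MS$.

On a point $X$ we have $\Psi(P)(X)=\big(\coprod_BP(\DD^m_X,B)\big)_+$, where $B$ runs through the closed subsets that are not quasi-finite over $X$. So $\Psi$ preserves colimits and inverts equivalences along supports. By \eqref{eq:cech} and Lemma \ref{lem:cells} we may replace $Q^c_m(Y)$ by $\A^m\times V$. Since $\Psi(\A^m\times V)=\Psi(\A^m)\wedge(J_mV)_+$, we may replace it by $\A^m$.

Let $F_n\subset J_m\A^m$ consist of the germs $f$ such that, for all $n'\ge n$, the germ $(f_i+st_i^{n'})_i$ has quasi-finite support over $X\times\Gm$. Here $s$ is the coordinate of $\Gm$. This filtration is exhaustive. Indeed, on a curve in a geometric fiber of the zero locus we have $\deg f_i=n'\deg t_i$ for all $i$, which contradicts Lemma \ref{lem:degree} for $n'$ large.

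Let $\bar F_n\subset\Psi(\A^m)$ be the image of $F_n$. Quasi-finiteness is checked on fibers, so $(f,s)\mapsto(f_i+st_i^n)_i$ extends the inclusion of $\bar F_n$ to $\bar F_n\otimes\Theta$. The inclusion is thus null by (M1). It follows that every map from a compact object to $\Psi(\A^m)$ is null.
\end{proof}

\section{Reconstruction}\label{sec:recon}
\subsection{Transfers of all codimensions}
\begin{theorem}[Zhang \cite{Zha} for $\star=\fr$]\label{thm:graded}
The functor $g^*$ induces a symmetric monoidal equivalence $\Mod_A(\MS)\simeq\MG$. Moreover $g_*g^*Y\simeq|Q(Y)|$, naturally in $Y\in\Cor$.
\end{theorem}
\begin{proof}
Let $F$ be a presheaf of spectra on $\Gys$ with $F(\emptyset)=0$. Let $F^m$ be the restriction of $\1(m)\otimes F$ to $\Sm_S$, and put $RF=\colim_mT^{-m}\otimes F^m\in\MS$, with transition maps given by $\kappa$. The functor $R$ preserves colimits and satisfies $R(\1(1)\otimes F)\simeq T\otimes RF$ and $RY=|Q(Y)|$. By Proposition \ref{prop:Q}, it takes all twists of Nisnevich and blowup squares to pushouts.

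It also inverts $\kappa\otimes Y$. To see this, consider
\[ T\otimes RY\to R(T\otimes Y)\to R(\1(1)\otimes Y)\simeq T\otimes RY. \]
The first map is invertible by Proposition \ref{prop:Q}. On the $m$-th term, the composite differs from the transition map only by an automorphism of a power of $T$ and by the cyclic permutation of $\1(1)^{\otimes(m+1)}$. The latter is trivial for even $m$, as $\1(1)$ is invertible. So the composite is bijective on maps from compact objects.

Thus $R$ factors through $\MG$. By Lemma \ref{lem:tel} it agrees there with $g_*$. Proposition \ref{prop:Q} now shows that $g_*\1\otimes Y\to g_*g^*Y$ is an equivalence, and the Barr--Beck theorem gives $\MG\simeq\Mod_{g_*\1}(\MS)$. If $\star=\fr$ we are done.

If $\star=\fsyn$, the functor $n\mapsto\1(n)$ is symmetric monoidal on the discrete group $\Z$. Over any smooth $S$-scheme, zero sections give maps $g^*\Th(\mathcal E)\to\1(\mathrm{rk}\,\mathcal E)$, which are symmetric monoidal in $\mathcal E$ by (M2). They are equivalences, being locally powers of $\kappa$. They therefore trivialize the Thom spectra of rank zero classes, and define an $\mathbb E_\infty$-map $\MGL\to g_*\1$. On each $T^{-m}\otimes\Th_m$ this is the map from Proposition \ref{prop:Q}, so it is an equivalence.
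\end{proof}

\subsection{Transfers of codimension zero}
\begin{theorem}\label{thm:recon}
For every qcqs scheme $S$, the functor $r\colon\MS^\star[z^{-1}]\to\MG$ is an equivalence. Consequently there are symmetric monoidal equivalences
\[ \MS^\fsyn(S)\simeq\Mod_\MGL(\MS(S)),\qquad\MS^\fr(S)\simeq\MS(S)\times\MS^{\mathrm{ex}}(S). \]
An object $E\in\MS^\fr(S)$ lies in the first factor if and only if $\lr{t^2}\colon\Gm\otimes E\to E$ is homotopic to the projection.
\end{theorem}
\begin{proof}
Put $\Lambda=T^{-1}\otimes\Theta\in\MS$ and let $\iota\colon\1\to\Lambda$ be the canonical map. By the framed case of Theorem \ref{thm:graded}, the map $\Theta\to\1(1)\simeq T$ defines a retraction $p$ of $\iota$ in $\MS$.

Let $\mathcal P$ be the category of presheaves of spectra on $\Cor$ that vanish on $\emptyset$, and let $\sigma\colon\mathcal P\to\MS^\star$ be the canonical functor. The functors taking $Y\in\Cor$ to $T^{-m}\otimes H_m(Y)$, $T^{-m}\otimes W_m(Y)$ and $T^{-m}\otimes Q_m(Y)$ preserve the zero object. So they extend to colimit preserving functors
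\[ v_m\to w_m\to q_m\colon\mathcal P\to\MS. \]
For $m=0$ all three take $F$ to the suspension spectrum of its underlying presheaf. We have $\colim v_m\simeq\colim w_m$ by Proposition \ref{prop:cone}, and $\colim q_m\simeq g_*r\sigma$ by Theorem \ref{thm:graded}. Lemma \ref{lem:H} provides natural maps
\[ \ell_m\colon v_mF\to\gamma_*(\Lambda^m\otimes\sigma F), \]
which turn the transition maps into $\iota$. By construction, the composite $v_mF\to q_mF\to g_*r\sigma F$ is the image under $r$ of $p^m\ell_m$. Below, a \emph{class} is a homotopy class of maps from a compact object of $\MS$.

\emph{Every class in $g_*r\sigma F$ lifts to $\gamma_*\sigma F$.} It comes from some $q_mF$, and lifts to $w_mF$ by taking constant germs. After increasing $m$ it lifts to $v_mF$. Now apply $p^m\ell_m$.

\emph{If a class $y$ in $v_0F$ vanishes in $g_*r\sigma F$, then $z\ell_0(y)=0$.} Choose $m\ge1$ such that $y$ vanishes in $q_mF$, and let $y_m$ be its image in $v_mF$. On $w_mF$ the element $\zeta$ acts as $0\in\A_0$, and this factors through $q_mF$. So $\zeta y_m$ vanishes in $w_mF$, and hence in $v_{m'}F$ for some $m'\ge m$. Since $\iota$ is split, $\ell_m(\zeta y_m)=0$.

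On the other hand, $\ell_m(y_m)=\iota^m\ell_0(y)$. By Lemma \ref{lem:H}, $\ell_m$ is equivariant when $u$ acts on $\Theta^m$ by $\lr{u^m}$ times scaling by $u^{-1}$. For the corresponding action on $T^m$, the element $\zeta$ acts as $z$, by Lemma \ref{lem:zeta}. Hence $\ell_m(\zeta y_m)=\iota^m(z\ell_0(y))$, and the claim follows.

Now let $E\in\MS^\star$ be arbitrary, and let $x\colon X\to E$ be a map from a smooth scheme with $r(x)=0$. By Lemma \ref{lem:tel}, $E\simeq\colim_nT^{-n}\otimes\sigma F_n$, where $F_n\in\mathcal P$ underlies $T^n\otimes E$. The map $x$ determines classes $y_n\colon T^n\otimes X\to v_0F_n$ such that $\ell_0(y_n)$ induces $x$. By compactness, $y_n$ vanishes in $g_*r\sigma F_n$ for some $n$. Therefore $zx=0$.

Together these statements show that $r$ is fully faithful on the compact generators of $\MS^\star[z^{-1}]$. It takes them to compact generators, so it is an equivalence. Finally, $\lr{t^2}=1$ in $\MG$. Conversely, if $\lr{t^2}$ acts trivially on $E$ then so does $z$, because $\zeta=2_*\zeta$.
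\end{proof}

\subsection{The Jacobian}
\begin{proposition}\label{prop:exotic}
If $S$ is a nonempty qcqs scheme, then $\MS^{\mathrm{ex}}(S)\neq0$.
\end{proposition}
\begin{proof}
Let $Z\to X$ be finite syntomic. Locally $L_{Z/X}$ is presented by a square matrix, and the determinants of these matrices glue to a section of $\det L_{Z/X}$. A framing turns this section into a function $\mathrm{Jac}\in\O(Z)$. It is compatible with base change. It is also multiplicative for compositions and products, since these have block triangular presentations.

Let $\Cor'$ be the symmetric monoidal category of free modules over the monoid $\A_0$ in $\Cor^\fsyn$. Its morphisms are finite syntomic spans with a function on $Z$, and composition multiplies the functions. The functor $\Cor'\to\Cor^\fsyn$ forgetting the function has discrete fibers on mapping spaces. So the identities above suffice to make $\mathrm{Jac}$ into a symmetric monoidal functor $\Cor^\fr\to\Cor'$ under $\Sm_S$. It induces
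\[ \MS^\fr\to\Mod_{\A_0}(\MS^\fsyn)\simeq\Mod_{\MGL\otimes\A_0}(\MS). \]
Since $\mathrm{Jac}\lr u=u^{\pm1}$, this functor takes $z$ to $[0]$.

If $z=1$, then $[0]=[1]$ in $\pi_0(\MGL\otimes\A_0)$, so that $\MGL\otimes\A_0/0=0$. Every oriented ring spectrum is an $\MGL$-module up to homotopy \cite[Theorem 1.1]{AHI}, and so would be $\A^1$-invariant. But let $k$ be a residue field of $S$ and $R=k[\varepsilon]/\varepsilon^2$. The pushforward of $\mathrm{KGL}_R$ is oriented, and $K_1(R[t])\neq K_1(R)$.
\end{proof}

\section{Cancellation}\label{sec:cancel}
In this section $S=\Spec(k)$ for an arbitrary field $k$. Let $\mathcal S$ be the category of Nisnevich sheaves of spectra on $\Sm_k$, and write $\gamma^*\colon\mathcal S\rightleftarrows\D\colon\gamma_*$ for the free--forgetful adjunction. Sheafification of additive presheaves with transfers is computed on underlying presheaves \cite[\S3.2]{EHKSY}, \cite[\S4.1]{EHKSY2}.

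\subsection{Negligible sheaves}
For $F\in\D$, restriction to the germ at $\infty$, with coordinate $1/a$, gives a map $F^{\P^1}\to J_1F$. Denote its fiber by $\Gamma_cF$. The endofunctors $X\otimes-$, $\Omega_T$ and $\Gamma_c$ of $\D$ preserve colimits and are lax $\D$-linear. A \emph{test functor} is a functor
\[ \E(N)=\pi_*\mathrm{map}(\Phi N,F), \]
where $F\in\D_\P$ and $\Phi$ is a finite, possibly empty, composite of these endofunctors. We call $N\in\D$ \emph{negligible} if all test functors vanish on it.

The negligible objects form a localizing tensor ideal $\mathcal N$ that is stable under $\Omega_T$. It is presentable. Indeed, sheaves equipped with a map $\epsilon$ and the homotopies of Definition \ref{def:inv} form a presentable category. Its forgetful functor to $\D$ has a left adjoint $\mathrm{Free}$, and $\mathcal N$ is the common kernel of the functors $\mathrm{Free}\circ\Phi$. So $\D/\mathcal N$ is presentably symmetric monoidal, and the test functors are jointly conservative on it.

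Call an object $P$ of $\mathcal S$ or $\D$ \emph{movable} if every map $K\to P$ from a compact object extends along $0\colon K\to\Theta\otimes K$. Let $\mathcal M\subset\mathcal S$ be the localizing subcategory generated by the movable objects.

\begin{lemma}\label{lem:movable}
If $N\in\D$ and $\gamma_*N\in\mathcal M$, then $N$ is negligible.
\end{lemma}
\begin{proof}
Let $F\in\D_\P$. Since $0^*\colon F^{\A^1}\to F$ factors through $F^{\Gm}$, the map $0^*\colon F^\Theta\to F$ is null. Write a movable $P\in\D$ as a filtered colimit of compact objects $K_i$. Each $K_i\to K_j$ extends to $\Theta\otimes K_i$ for $j$ large. So the pro-spectrum $\mathrm{map}(K_i,F)$ is zero, and $\mathrm{map}(P,F)=0$.

A colimit preserving lax $\mathcal S$-linear functor $\Phi$ preserves movable objects, because $\Phi K\to\Phi(\Theta\otimes K)$ factors through $\Theta\otimes\Phi K$. Hence $\gamma^*\mathcal M\subset\mathcal N$ and $\gamma_*\gamma^*\mathcal M\subset\mathcal M$. We conclude using the bar resolution $N\simeq|\gamma^*(\gamma_*\gamma^*)^\bullet\gamma_*N|$.
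\end{proof}

Suppose that $\Gm$ acts on $N\in\D$. Pulling back along $\Gm\otimes\Phi N\to\Phi N$ and applying $\epsilon\colon F^{\Gm}\to F$ defines an operator $\epsilon$ on $\E(N)$. It commutes with maps that are equivariant up to homotopy, and with the boundary maps of equivariant cofiber sequences. Definition \ref{def:inv} gives three rules.
\begin{itemize}
\item The operator $\epsilon$ does not change if the action of $u$ is \emph{twisted}, that is, multiplied by some $\lr{u^j}$.
\item If the action map extends over $u=0$, then $\epsilon$ is induced by its value at $0$.
\item If the action map extends over $u=\infty$, then $\epsilon=1$.
\end{itemize}

\begin{lemma}\label{lem:eps}
Let $N\in\D$.
\begin{enumerate}
\item Let $u\in\Gm$ act on $T$ by scaling by $u$, or by $u^{-1}$. Then $\epsilon$ is unipotent on $\E(T\otimes N)$ and on $\E(\Omega_TN)$.
\item Smooth blowup squares are cocartesian in $\D/\mathcal N$.
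\end{enumerate}
\end{lemma}
\begin{proof}
For $(v,s)\in\A^2\setminus0$, the germ $\{a=vt+st^2\}$ is quasi-finite over the $a$-line, and it is empty where $a\neq0$. By Lemma \ref{lem:H} it defines a map $(\A^2\setminus0)\otimes\Theta\to\Theta$ in $\D$. For $s=0$ this is scaling by $u=v^{-1}$, up to a twist.

Any $F$-cohomology class on $\A^2\setminus0$, when restricted to $\Gm\times0$, extends over $v=0$. Indeed, the obstruction factors through $0^*\colon F^{\Theta\otimes\Theta}\to F^\Theta$, which is null. Hence for scaling by $u$ we have $\epsilon=1$ on $\E(\Theta^n\otimes N)$ and on $\E(N^\Theta)$.

(1) Scaling by $u$ on $\A_\infty/\infty$ extends over $u=\infty$. The claim for $u$ thus follows from the cofiber sequence $\A_\infty/\infty\to T\to\Theta$. The claim for $u^{-1}$ follows by conjugating with the involution $a\mapsto1/a$ of $T\simeq\fib(\P^1\to\1)$.

(2) Let $\tilde\A^n$ be the blowup of $\A^n$ at the origin, and let $C$ be the cofiber of $\tilde\A^n/\P^{n-1}\to\A^n/0$. By (M3) it suffices to show that $C$ is negligible. Scaling on $C$ extends over $u=0$ by zero, so $\epsilon=0$ on $\E(C)$. On the other hand, $C$ is a finite equivariant extension of shifts of $\1$, $\P^{n-1}$, $\Theta^n$ and $\tilde\A^n/(\tilde\A^n\setminus\P^{n-1})$. The last of these is built from objects $\Theta\otimes V$, with $V\subset\P^{n-1}$ open. So $\epsilon$ is also unipotent on $\E(C)$, and $\E(C)=0$.
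\end{proof}

\subsection{A moving lemma}
\subsubsection{}
Consider the category of pairs $(X,U)$, where $X\in\Sm_k$ and $U\to\P^1_X$ is étale. A presheaf on $\Sm_k$ defines a presheaf on pairs via $(X,U)\mapsto U$. For a presheaf of spectra $F$ on pairs, let $F\to LF$ be the localization that imposes, in the variable $U$, Zariski descent and excision for those Nisnevich squares whose closed subset is quasi-finite over $X$. Let $\Gamma F\in\mathcal S$ be the sheafification of
\[ X\mapsto\fib\big(LF(\P^1_X)\to LF((\P^1_X)^h_{\infty})\big). \]
The functor $\Gamma$ preserves colimits. If $F\in\D$, then $LF=F$ and $\Gamma F=\gamma_*\Gamma_cF$.

Let $X$ be a point, with closed point $x$. For a closed point $y\in\P^1_x$ let $\O^h_y$ be the henselian local ring of $\P^1_X$ at $y$. Let $\O_\eta$ and $\O^h_{y,\eta}$ be the local rings of $\P^1_X$ and $\Spec(\O^h_y)$ at the generic point of the fiber over $x$. We call these last two \emph{Gauss rings}.

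\begin{lemma}\label{lem:adelic}
The stalks of $\Gamma F$ depend only on the values of $F$ on the rings $\O^h_y$ and on Gauss rings. If $F$ vanishes on Gauss rings, then $\Gamma F(X)\simeq\bigoplus_{y\neq\infty}F(\O^h_y)$.
\end{lemma}
\begin{proof}
All squares used to define $L$ split over $\O_y^h$. They also split over Gauss rings, since these are local and miss every closed subset that is quasi-finite over the base. So $F$ and $LF$ agree on all of these rings. Apply excision to the closed subsets $B\subset\P^1_X$ that are finite over $X$, and take the colimit over $B$. This gives a fiber sequence
\[ \bigoplus_y\fib\big(F(\O^h_y)\to F(\O^h_{y,\eta})\big)\to LF(\P^1_X)\to F(\O_\eta), \]
from which both claims follow.
\end{proof}

\subsubsection{}
Call a smooth affine $k$-scheme \emph{parallelizable} if each of its components has trivial tangent bundle.

\begin{lemma}\label{lem:spray}
Let $V$ be parallelizable and connected of dimension $d>0$, and let $B\subsetneq V$ be closed. There are an integer $e$ and correspondences $\Pi\colon V\times\A^e\times\A^d\to V$ and $\Pi'\colon V\times\A^e\to V$ in $\Cor$ with the following properties.
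\begin{enumerate}
\item $\Pi|_{V\times\A^e\times0}\simeq\mathrm{pr}_V+\Pi'$.
\item Let $\Sigma\subset V\times\A^{e+d}$ be the closed set of those $(v,p,y)$ for which $\Pi(v,p,y)$ or $\Pi'(v,p)$ meets $B$. Then $\Sigma$ contains no fiber of the projection to $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I\subset\O(V\times V)$ be the ideal of the diagonal. Choose $f_1,\dots,f_d\in I$ giving a basis of $I/I^2$, generators $q_j$ of $I^2$, and a finite map $x\colon V\to\A^d$. With new variables $p=(p_{ij})\in\A^e$ and an integer $n\geq2$, put
\[ F_i(v,w,p)=f_i(v,w)+\sum_jp_{ij}q_j(v,w)+(x_i(w)-x_i(v))^n. \]
We claim that $(v,w,p)\mapsto(v,p,F)$ is finite for $n$ large. The $f_i$ and $q_j$ are integral over $\O(V)[x(w)]$. So there is a constant $c$ such that $|f_i|,|q_j|\le|x(w)|^c$ for every valuation at which $v$ is integral and $|x(w)|:=\max_i|x_i(w)|>1$. If $n>c$ and $p$ is integral too, then some $F_i$ is not integral. The map is thus proper and affine, which proves the claim.

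Being a finite map of smooth schemes of the same dimension, it is finite syntomic. Its cotangent complex is $\O^d\to w^*\Omega_V$, which we frame using the basis $f$ of $\Omega_V=I/I^2$. Together with the projection to $w$, this defines $\Pi$. Since $F\equiv f$ modulo $I^2$, the diagonal is open and closed in $\{F=0\}$ and carries the trivial framing. This proves (1), with $\Pi'$ the complement of the diagonal.

Fix a geometric point $v$. The set where $\Pi$ meets $B$ has dimension at most $\dim B+e<d+e$. If $w\neq v$ then some $q_j(v,w)\neq0$, so $F=0$ imposes $d$ independent conditions on $p$. Hence the set of $p$ where $\Pi'$ meets $B$ has dimension at most $\dim B+e-d<e$.
\end{proof}

Let $V$ be parallelizable and $B\subset V$ closed and nowhere dense. Put $h=Q_0(V)$. Let $h^\eq(X,U)\subset h(U)$ consist of the correspondences $U\leftarrow Z\to V$ for which the preimage of $B$ is quasi-finite over $X$. Group completing sectionwise, we obtain presheaves of spectra
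\[ P^\eq_{V,B}=(h^\eq)^\gp/Q_0(V\setminus B)^\gp\longrightarrow P_{V,B}=h^\gp/Q_0(V\setminus B)^\gp. \]
Over a Gauss ring, a quasi-finite preimage of $B$ misses the closed fiber of $Z$ and is therefore empty. So $P^\eq_{V,B}$ vanishes on Gauss rings.

\begin{proposition}\label{prop:moving}
\leavevmode
\begin{enumerate}
\item The cofiber of $\Gamma P^\eq_{V,B}\to\Gamma P_{V,B}$ lies in $\mathcal M$.
\item For every additive presheaf of spectra $F$ on $\Cor$, the cofiber of $\Gamma F\to\Gamma L_\Nis F$ lies in $\mathcal M$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We may assume that $V$ is connected of dimension $d>0$. Put $C=h^\gp/(h^\eq)^\gp$. By Mayer--Vietoris, $\Gamma C$ is a finite limit of the sheaves obtained by evaluating $LC$ on $\A_0\times X$, on $\A_\infty\times X$, on $\Gm\times X$ and on the germ at $\infty$. We show that each of these is movable. So we may restrict to pairs lying over one affine chart of $\P^1$, whose coordinate we call $a$.

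In the notation of Lemma \ref{lem:spray}, put
\[ \lambda_n(a,s)=(a^{n},a^{n^2},\dots,a^{n^e},\ sa^{n^{e+1}},\dots,sa^{n^{e+d}})\in\A^{e+d}. \]
Let $h_n\subset h$ be the submonoid of correspondences $U\leftarrow Z\xrightarrow vV$ such that, for all $n'\ge n$, the preimage of $\Sigma$ under $(v,\lambda_{n'})\colon Z\times\Gm\to V\times\A^{e+d}$ is quasi-finite over $X\times\Gm$.

This filtration is exhaustive. To see this, fix finitely many equations $\sum_\alpha c_\alpha(v)(p,y)^\alpha$ for $\Sigma$, and suppose that the preimage for $\lambda_n$ contains a curve in a geometric fiber. By Lemma \ref{lem:spray}(2), one of the equations gives a relation $\sum_\alpha c'_\alpha a^{n_\alpha}=0$ on the curve in which not all $c'_\alpha$ vanish. Here $c'_\alpha$ is a nonzero constant multiple of $c_\alpha(v)$. For $n$ large, the exponents $n_\alpha$ differ pairwise by at least $n$. Let $c'$ be the nonzero coefficient with the largest exponent. At each pole of $a$ we get $|c'||a|^n\le\max_\alpha|c'_\alpha|$. Summing over the poles gives $n\deg a\le2\sum_\alpha\deg c'_\alpha$. For $n$ large this contradicts Lemma \ref{lem:degree}.

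Composition with $\Pi(-,\lambda_n(a,s))$ is an additive map $h_n(X,U)\to h(U\times\A^1)$. Over $s\neq0$ it lands in $h^\eq$. At $s=0$ it is the sum of the inclusion and a map $h_n\to h^\eq$, induced by $\Pi'$. As quasi-finiteness is checked on fibers, it takes $h_n\cap h^\eq$ into $h^\eq(X\times\A^1,U\times\A^1)$. With $C_n=h_n^\gp/(h_n\cap h^\eq)^\gp$, we have thus lifted $C_n\to C$ along $0^*\colon C^\Theta\to C$. Since $C=\colim_nC_n$, the four sheaves above are movable.

(2) Consider a Nisnevich square given by an étale map $V'\to V$ of parallelizable schemes that is an isomorphism over a principal closed subscheme $B\subset V$. Its total cofiber, formed in additive presheaves on $\Cor$, is the cofiber of $P_{V',B}\to P_{V,B}$. We claim that $\Gamma$ takes it into $\mathcal M$. We may assume that $V$ is connected. Since $k$ is a field, either $B=V$ and the square is trivial, or $B$ is nowhere dense. In the second case $P^\eq_{V',B}\to P^\eq_{V,B}$ is an equivalence on henselian local rings: both sides are the group completion of the correspondences in $h^\eq$ all of whose components meet $B$. The claim follows from Lemma \ref{lem:adelic} and (1).

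On parallelizable schemes, excision for these squares is equivalent to Nisnevich descent \cite[Proposition 2.3.2 and Theorem 3.2.5]{AHW}. Their total cofibers vanish on points, as does the cofiber of $F\to L_\Nis F$. So this cofiber receives a map from an object of the localizing subcategory generated by the total cofibers, which is an equivalence on parallelizable schemes. By Lemma \ref{lem:adelic}, $\Gamma$ inverts such a map.
\end{proof}

\subsection{Proving cancellation}
\begin{theorem}\label{thm:cancel}
The functor $T\otimes-$ is fully faithful on $\D/\mathcal N$.
\end{theorem}
\begin{proof}
The functor $\Omega_T$ descends to $\D/\mathcal N$ and is right adjoint to $T\otimes-$ there. By \cite[Lemma A1.1.1]{Joh}, it suffices to find any natural equivalence $\id\simeq\Omega_T(T\otimes-)$. Both sides preserve colimits, so it is enough to construct it on $Y\in\Cor$. When checking that a natural map is an equivalence, we may assume that $Y$ is parallelizable.

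Let $M(X)\subset W_1(Y)(\P^1_X)$ consist of the germs $Z$ such that $Z|_{t=0}$ is finite over $X$ and avoids $a=\infty$. Let $M^\circ(X)=M(X)\cap H_1(Y)(\P^1_X)$. These are presheaves with transfers, natural in $Y$. Over a point $X$, a section of $M$ is a finite sum of germs at closed points $y\ne\infty$. Apply the argument of Lemma \ref{lem:H} to each of them, with the roles of $a$ and $t$ exchanged. It shows that a section of $M$ is the same as a correspondence $\DD^1_X\leftarrow Z\to Y\times\A^1_a$ of codimension zero. So $\delta$ induces an equivalence $J_1(Y\otimes\A^1)\simeq M^\gp$, and $M^\circ$ is the locus where $a\colon Z\to\A^1_X$ is quasi-finite along $t=0$. We obtain a natural zigzag in $\D$:
\begin{multline*}
\Omega_T(T\otimes Y)\xleftarrow{\alpha}\Gamma_c(T\otimes Y)\xrightarrow{\beta}\Gamma_c(\Theta\otimes Y)\xleftarrow{\varphi}(M^\circ)^\gp\\
\xrightarrow{\psi}J_1(Y\otimes\A^1)\xrightarrow{\beta'}Y\otimes\A^1\xleftarrow{\alpha'}Y.
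\end{multline*}
Here $\beta'$ is restriction to $t=0$, and $\alpha'$ is the zero section.

\emph{Step 1: $\varphi$ and $\psi$ have negligible cofibers.} Take $V=Y\times\A^1$ and $B=Y\times0$, so that $L_\Nis P_{V,B}=\Theta\otimes Y$. Let $H^\eq\subset H_1(Y)$ be the presheaf on pairs where $Z|_{t=0}$ is quasi-finite over $X$. It is trivial on Gauss rings. By Lemmas \ref{lem:H} and \ref{lem:adelic}, both maps in
\[ \gamma_*(M^\circ)^\gp\to\Gamma\big((H^\eq)^\gp\big)\leftarrow\Gamma P^\eq_{V,B} \]
are equivalences. This identifies $\gamma_*\varphi$ with the composite $\Gamma P^\eq_{V,B}\to\Gamma P_{V,B}\to\Gamma L_\Nis P_{V,B}$. Its cofiber lies in $\mathcal M$ by Proposition \ref{prop:moving}.

For $\psi$, let $M_n\subset M$ be the submonoid where $a+st^{n'}\colon Z\times\Gm\to\A^1_{X\times\Gm}$ is quasi-finite along $t=0$ for all $n'\ge n$. If $a+st^{n'}$ is constant on a curve, then $\deg a=n'\deg t$. So the filtration is exhaustive by Lemma \ref{lem:degree}. As before, replacing $a$ by $a+st^n$ on $M_n$ shows that the cofiber of $\gamma_*\psi$ is movable. Now apply Lemma \ref{lem:movable}.

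\emph{Step 2: the map $\rho=\beta'\psi\varphi^{-1}\beta$ is an equivalence in $\D/\mathcal N$.} Let $\Gm$ act by pullback along $t\mapsto ut$. On $\Theta$ this is scaling by $u^{-1}$, up to a twist. Use the same scaling on $T$, and the trivial action on $Y\otimes\A^1$. Then $\beta$, $\varphi$, $\psi$ and $\beta'$ commute with $\epsilon$.

The fiber of $\beta$ is $\Gamma_c(\A_\infty/\infty\otimes Y)$, on which the action extends over $u=0$ by zero. The action on $J_1(Y\otimes\A^1)$ extends over $u=0$ by the projection onto constant germs. So $\E(\beta)$ and $\E(\beta')$ become isomorphisms after inverting $\epsilon$, and hence so does $\E(\rho)$. But $\epsilon$ is the identity on $\E(Y\otimes\A^1)$. It is unipotent on $\E(\Gamma_c(T\otimes Y))$ by Lemma \ref{lem:eps}(1), applied to the test functor $\E\circ\Gamma_c$. Therefore $\E(\rho)$ is an isomorphism.

\emph{Step 3: the map $\alpha\rho^{-1}\alpha'\colon Y\to\Omega_T(T\otimes Y)$ is an equivalence in $\D/\mathcal N$.} Now let $\Gm$ act by pullback along $a\mapsto a/u$. On $Y\otimes\A^1$ this is scaling by $u$, up to a twist, by \eqref{eq:delta}. Let it act trivially on $Y$. All maps in the zigzag commute with the new operator $\epsilon$.

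The cofibers of $\alpha$ and $\alpha'$ are $\fib(J_1(T\otimes Y)\to T\otimes Y)$ and $Y\otimes\A^1/0$. On both, the action extends over $u=0$ by zero; for the first, recall that the germ coordinate is $1/a$. So $\E(\alpha\rho^{-1}\alpha')$ becomes an isomorphism after inverting $\epsilon$. By Lemma \ref{lem:eps}(1), $\epsilon$ is already invertible on its source and target.
\end{proof}

\section{Applications}\label{sec:app}
By Theorem \ref{thm:recon}, the infinite $\P^1$-loop sheaf of a motivic spectrum has canonical framed transfers, and that of an $\MGL$-module has canonical finite syntomic transfers. In other words, we have an adjunction
\[ \sigma^\infty\colon\D^\star(S)\rightleftarrows\MS^\star(S)[z^{-1}]\simeq\Mod_A(\MS(S))\colon\omega^\infty. \]

\begin{theorem}\label{thm:main}
Let $k$ be a field. Then $\omega^\infty$ restricts to equivalences
\[ \MS(k)^\eff\simeq\D^\fr_\P(k)\qquad\text{and}\qquad\Mod_\MGL(\MS(k))^\eff\simeq\D^\fsyn_\P(k). \]
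\end{theorem}
\begin{proof}
By (M1), there is a class $\xi_0\in\pi_0\Gm$ mapping to $[0]\in\pi_0\A_0$ and $[1]\in\pi_0\A_\infty$. The class $\xi=2_*\xi_0$ has the same images. In $\MS^\star[z^{-1}]$ it satisfies $\lr t\circ\xi=\xi$, because $\lr{t^2}=1$ there. Taking $\epsilon=\xi^*$, we see that every sheaf $\omega^\infty E$ is $\P^1$-homotopy invariant. In particular $\sigma^\infty$ kills $\mathcal N$. Together with Lemma \ref{lem:eps}(2), this gives
\[ (\D/\mathcal N)[T^{-1}][z^{-1}]\simeq\MS^\star[z^{-1}]. \]

By Theorem \ref{thm:cancel}, the ring $[T^3,T^3]\simeq[\1,\1]$ in $\D/\mathcal N$ is commutative. So the cyclic permutation of $T^3$ is trivial, and $(\D/\mathcal N)[T^{-1}]$ is the category of sequential $T$-spectra \cite[\S2.2]{Rob}. Using Theorem \ref{thm:cancel} again, $\D/\mathcal N\to(\D/\mathcal N)[T^{-1}]$ is fully faithful. In particular $\zeta$ and $z$ are defined in $\D/\mathcal N$, and $\sigma^\infty$ identifies $(\D/\mathcal N)[z^{-1}]$ with the effective subcategory. Hence $\omega^\infty$ is fully faithful on effective objects. Its image consists of the sheaves that are right orthogonal to $\mathcal N$ and on which $z=1$.

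Let $F\in\D_\P$. It is right orthogonal to $\mathcal N$ by definition, so it remains to prove that $z=1$ on $F$. Since $(1-\zeta)\P^1=0$, Mayer--Vietoris gives an isomorphism of rings up to homotopy
\[ (1-\zeta)\Gm\simeq\A_0/0\times\A_\infty/\infty. \]
On the factor of $\D/\mathcal N$ where $z=0$, the ring map $\lr-\colon\Gm\to\1$ factors through this product. That factor therefore splits into two parts, on which $\lr t$ and $\lr{t^{-1}}$ respectively extend over $t=0$ by zero. The component of $F$ in either part is again $\P^1$-homotopy invariant, and on it
\[ \id\simeq\epsilon\circ\mathrm{pr}^*\simeq\epsilon\circ\lr{t^{\pm1}}\circ\mathrm{pr}^*\simeq0. \]
So both components vanish.
\end{proof}

\begin{corollary}
Let $k$ be a field.
\begin{enumerate}
\item The subcategory $\D^\star_\P(k)\subset\D^\star(k)$ is closed under limits and colimits, and its objects satisfy smooth blowup excision.
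\item Let $L_\P$ be the reflection onto $\D^\star_\P(k)$. For $Y\in\Sm_k$ let $h^\star(Y)$ be the presheaf on $\Cor^\star(k)$ that it represents. Then
\[ \omega^\infty\Sigma^\infty_+Y\simeq L_\P\,h^\fr(Y)^\gp\qquad\text{and}\qquad\omega^\infty(\MGL\otimes\Sigma^\infty_+Y)\simeq L_\P\,h^\fsyn(Y)^\gp. \]
In particular $\omega^\infty\MGL$ is the $\P^1$-homotopy localization of the group completed stack of finite syntomic schemes.
\item Let $F$ be a Nisnevich sheaf of spectra with finite flat transfers in the sense of \cite{Bac}, such that $0^*\simeq1^*\colon F^{\P^1}\to F$ as maps with transfers. Then there is a unique effective $\MGL$-module $E$ with $\omega^\infty E\simeq F$ in $\D^\fsyn(k)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, $\D^\star_\P(k)$ is reflective with $L_\P=\omega^\infty\sigma^\infty$, and $\omega^\infty$ preserves colimits. This gives (1) and (2). For (3), restrict $F$ to finite syntomic correspondences.
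\end{proof}

\begin{remark}
After $\A^1$-localization, $[1]\in\pi_0\Gm$ has the properties that characterize $\zeta$, so $z=1$. Thus $\MS^{\mathrm{ex}}(S)$ is invisible to $\A^1$-homotopy theory. Theorem \ref{thm:recon} then specializes to the equivalences $\SH^\fr(S)\simeq\SH(S)$ of \cite{Hoy} and $\SH^\fsyn(S)\simeq\Mod_\MGL(\SH(S))$ of \cite{EHKSY2}. Neither of these was used above.
\end{remark}

\end{document}
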